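# Noether's problem for connected groups, Dixmier's fourth problem, and the weak Gelfand–Kirillov conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a connected semisimple group $G=\mathrm{SL}_2^{107}/\mu_2^{11}$ whose generically free linear quotients have nonzero unramified cohomology in degree four. This answers Noether's problem for connected groups over $\mathbb C$ negatively, and with it Dixmier's fourth problem. We also give a 66-dimensional counterexample to the weak Gelfand–Kirillov conjecture of Alev, Ooms and Van den Bergh. The latter argument uses the finite monodromy carried by a single orbit with disconnected stabilizer.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of characteristic $\ne2$. In statements about Lie algebras it has characteristic $0$. Recall that rational $\Rightarrow$ stably rational $\Rightarrow$ retract rational.

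### Previous results

**Noether's problem.** Let $V$ be a generically free representation of a linear algebraic group $G$. Is $k(V)^G$ stably rational?

Saltman [Sa] found finite groups for which it is not. For connected $G$ the question has remained open; see [CS, Ba]. Positive answers are known in special cases, such as $\mathrm{Spin}_n$ for $n\le14$ (see [RS]) and $\mathrm{PGL}_n$ for $n\mid420$, with rationality for $n=5$ proved recently in [Be].

In characteristic $0$, the low-degree obstructions are known to vanish as follows. Bogomolov [Bo] proved that unramified cohomology vanishes in degrees $1$ and $2$ for all connected $G$. By work of Saltman, Merkurjev, Garibaldi and Baek, it vanishes in degree $3$ for all simple groups and all semisimple groups of homogeneous Dynkin type; see [Ba] and its introduction. This includes every central quotient of $\mathrm{SL}_2^n$.

**Dixmier's fourth problem** [Di]. Let $D(\mathfrak g)$ be the skew field of fractions of the enveloping algebra of a finite-dimensional Lie algebra $\mathfrak g$. Is its centre purely transcendental over $k$? This is known for solvable and semisimple algebras, in dimension at most $8$, for algebraic Lie algebras of dimension $9$, and in further cases surveyed in [Oo].

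**The weak Gelfand–Kirillov conjecture.** A *Weyl skew field* is the skew field of fractions of a Weyl algebra over a field. Gelfand and Kirillov conjectured that, for algebraic $\mathfrak g$, $D(\mathfrak g)$ is a Weyl skew field over a purely transcendental extension of $k$.

Counterexamples were found by Alev, Ooms and Van den Bergh [AOV] and by Premet [Pr]. They become Weyl skew fields after a finite extension of the centre. It was conjectured in [AOV] that this happens for every algebraic Lie algebra; see [Pr, §1.2].

### New results

**Theorem A.** *Let $G=\mathrm{SL}_2^{107}/\mu_2^{11}$ be the connected semisimple group defined in §4. For every generically free representation $V$ of $G$,*
$$H^4_{\mathrm{nr}}\big(k(V)^G/k,\ \mathbb Z/2\big)\ne0 .$$
*Hence $k(V)^G$ is neither stably rational nor retract rational. The same holds for the homogeneous space $\mathrm{SL}_N/G$, for every embedding $G\subset\mathrm{SL}_N$.*

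By the results quoted above, in characteristic $0$ this is the lowest degree in which such a group can have an obstruction.

**Theorem B.** *For $G$ and $V$ as in Theorem A, put $\mathfrak g=\mathfrak{sl}_2^{107}\ltimes V^*$, with $V^*$ an abelian ideal. The centre of $D(\mathfrak g)$ is not retract rational over $k$. In particular, it is not purely transcendental.*

**Theorem C.** *There is an algebraic Lie algebra $\mathfrak h$ of dimension $66$ such that:*

1. *the centre $Z$ of $D(\mathfrak h)$ is purely transcendental over $k$;*
2. *the general coadjoint orbit of $\mathfrak h$ is not stably rational;*
3. *for no field extension $Z'/Z$ is $\operatorname{Frac}(D(\mathfrak h)\otimes_ZZ')$ a Weyl skew field.*

We do not settle Noether's problem for simple groups such as $\mathrm{PGL}_n$ and $\mathrm{Spin}_n$.

### Method

The starting idea for Theorem C comes from Iglesias-Zemmour and Ziegler [IZ]. They show that a Hamiltonian $N$-space lying over a single coadjoint orbit $\mathcal O=N/N_c$ is a flat bundle
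$$\widetilde{\mathcal O}\times_\Gamma(\text{fibre}),\qquad \widetilde{\mathcal O}=N/N_c^\circ,\qquad \Gamma=N_c/N_c^\circ,$$
and that it need not split. Thus a connected group can carry finite monodromy over one orbit. A similar cover appears in our proof of Albert's classical theorem (Lemma 1).

For Theorem A, the cover $\widetilde{\mathcal O}\to\mathcal O$ of the open orbit of $2\times2\times2$ tensors produces square classes from torsors of a connected group. These classes depend on choices, but their valuations control the ramification of a degree-four invariant. We combine this with the device of Colliot-Thélène and Ojanguren [CO]: give one class two presentations that cannot both ramify.

For Theorem C, we construct a non-split flat bundle over a rational coadjoint orbit. Its general leaves are coadjoint orbits of a larger algebra, and they are not stably rational.

## 2. Standard facts

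For a field $K\supset k$, write $H^n(K)=H^n(K,\mathbb Z/2)$. Write $(a_1,\dots,a_n)$ for the cup product of the classes of $a_i\in K^\times$. The ring $H^*(K)$ is commutative, and $(a,a)=0$ because $-1$ is a square.

A *symbol* will mean a class $(a,b)\in H^2(K)$, that is, the class of a quaternion algebra. Zero is a symbol. We use the following facts.

**(F1) Residues** [GMS, Part 1, §7]. A discrete valuation of $K$, trivial on $k$ and with residue field $\kappa$, gives a map $\partial:H^n(K)\to H^{n-1}(\kappa)$. It factors through the completion $L$. For any uniformizer $t$,
$$H^*(L)=H^*(\kappa)\oplus(t)H^*(\kappa),\qquad \partial\big(x+(t)y\big)=y .$$
A class is *unramified* at the valuation if $\partial$ kills it. These classes form a subring.

**(F2) The obstruction** [CO], [Me]. Let $H^n_{\rm nr}(K/k)$ consist of the classes unramified at all such valuations. It is a stable birational invariant. For $n>0$ it vanishes if $K/k$ is retract rational.

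**(F3) Versality** [GMS, Part 1, §5 and Theorem 12.3]. Let $V$ be a generically free representation of $G$. A natural transformation $H^1(-,G)\to H^n(-)$ on fields over $k$ is zero if it vanishes on the generic $G$-torsor over $k(V)^G$.

**(F4) Common slot lemma** [La, Chapter III, §4]. If $(a,c)=(b,d)$, there is $f\in K^\times$ with
$$(a,c)=(a,f)=(b,f)=(b,d).$$

**(F5) Pfister quadrics.** Let $K'$ be the function field of the quadric defined by a nondegenerate subform of $\langle\!\langle a_1,\dots,a_n\rangle\!\rangle$ of dimension greater than $2^{n-1}$. Then
$$\ker\big(H^n(K)\to H^n(K')\big)=\{0,(a_1,\dots,a_n)\}.$$
We need $n=2$, which is Witt's theorem on conics, and $n=4$, for which see [JR] or [OVV, Theorem 2.1].

## 3. Monodromy and grids of quaternion algebras

The first lemma is Albert's classical theorem. We give a proof that exhibits the common slot as the monodromy of an orbit.

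**Lemma 1.** *If $q_1,q_2,q_3\in H^2(K)$ are symbols with sum zero, then $q_i=(s,c_i)$ for some $s,c_1,c_2,c_3\in K^\times$. In particular, $q_iq_j=0$ for all $i,j$.*

*Proof.* Let $D_i$ be the corresponding quaternion algebras. Then $D_1\otimes D_2\otimes D_3\cong\operatorname{End}_K(T)$, where $\dim T=8$. Over a separable closure, the action of $\prod\mathrm{GL}_1(D_i)$ on $T$ becomes that of $\mathrm{GL}_2^3$ on $2\times2\times2$ tensors. The variety of decomposable tensors in $\mathbb P(T)$ is defined over $K$, and is the product of the three conics of the $D_i$.

Let $\mathcal O\subset T$ be the open orbit, geometrically that of $v_1^{\otimes3}+v_2^{\otimes3}$ for a basis $v_1,v_2$. Each of its points is a pencil of $2\times2$ matrices with exactly two singular members. It is therefore uniquely a sum of two decomposable tensors. The stabilizer has component group $\mathbb Z/2$, and the double cover $\widetilde{\mathcal O}\to\mathcal O$ orders the two summands.

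Since $K$ is infinite, $\mathcal O$ has a $K$-point. The fibre above it has a point over some $K(\sqrt s)$. The first summand then gives a point of each conic over $K(\sqrt s)$. So this field splits every $D_i$, which means that $q_i=(s,c_i)$. The last assertion follows from $(s,s)=0$. ∎

Let $e_1,e_2,e_3$ be the nonzero vectors of $\mathbb F_2^2$, and put
$$M=\mathbb F_2^2\otimes\mathbb F_2^2,\qquad e_{ij}=e_i\otimes e_j,\qquad S=\{0\}\cup\{e_{ij}:1\le i,j\le3\}.$$

A *grid* over $K$ is an additive map $g:M\to H^2(K)$ whose nine entries $g_{ij}=g(e_{ij})$ are symbols. Each row and each column of entries sums to zero. Define
$$\delta(g)=g_{11}g_{22}\in H^4(K).$$

For every grid,
$$g_{ij}\,g_{lm}=\begin{cases}\delta(g)&\text{if }i\ne l\text{ and }j\ne m,\\ 0&\text{otherwise.}\end{cases}\tag{1}$$
The second case is Lemma 1. In the first case, adding $g_{lj}$ or $g_{im}$ to $g_{lm}$ does not change the product. So for fixed $(i,j)$ the product is the same for all four cells $(l,m)$ outside its row and column. Given any two cells, some cell lies outside the rows and columns of both. Hence all these products agree.

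For the rest of this section, $L\supset k$ is complete for a discrete valuation trivial on $k$, with residue field $\kappa$.

**Lemma 2.** *If all nine entries of a grid $g$ over $L$ are ramified, then $\delta(g)=0$.*

*Proof.* Apply Lemma 1 to each row to write $g_{ij}=(s_i,c_{ij})$.

Suppose that $s_i$ has even valuation. We may take it to be a unit. Then every residue in row $i$ lies in $\{0,(\bar s_i)\}$. The three residues are nonzero, so they are equal, and their sum is nonzero. This is a contradiction.

Thus every $s_i$ has odd valuation, and we may take it to be a uniformizer. Using $(s_i,s_i)=0$, we may also take every $c_{ij}$ to be a unit. Then $\partial g_{ij}=(\bar c_{ij})$.

Column $j$ sums to zero. Taking residues and using Hensel's lemma shows that $c_{1j}c_{2j}c_{3j}$ is a square. With $a=s_1s_3$ and $b=s_2s_3$, the column relation therefore reads
$$(a,c_{1j})=(b,c_{2j}).$$
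By (F4) there are $f_1,f_2$ such that
$$(a,c_{1j})=(a,f_j)=(b,f_j)=(b,c_{2j})\qquad(j=1,2).$$
Applying these identities one at a time gives
$$\begin{aligned}(a,c_{11},c_{22})&=(b,f_1,c_{22})=(b,f_1,f_2)=(a,f_1,f_2)\\&=(a,c_{11},f_2)=(b,c_{11},c_{22}).\end{aligned}$$
Since $ab=s_1s_2$ modulo squares, $(s_1s_2,c_{11},c_{22})=0$. Hence
$$\delta(g)=(s_1,s_2,c_{11},c_{22})=(s_1,s_1s_2,c_{11},c_{22})=0.\qquad∎$$

Call two grids $g,h$ over a field *linked* if $g(x)+h(y)$ is a symbol for all $x,y\in S$. By Lemma 1 and bilinearity, linked grids satisfy
$$g(x)\,h(y)=0\qquad(x,y\in M).\tag{2}$$

**Lemma 3.** *Let $g,h$ be linked grids over $L$. If $\delta(h)$ is ramified, then $\delta(g)=0$.*

*Proof.* A product of unramified classes is unramified. By (1), any two unramified entries of $h$ therefore share a row or a column. So all of them lie in one row or in one column. A parallel row or column consists of three ramified entries.

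The corresponding three tensors $e_{ij}$, together with $0$, form a two-dimensional subspace $P\subset M$ contained in $S$. The map $\partial h$ is injective on $P$. Choose a linear map
$$\lambda:H^1(\kappa)\to P\qquad\text{with}\qquad\lambda\,\partial h|_P=\mathrm{id}_P .$$

There is a linear map $\mu:M\to P$ that is nonzero on every $e_{ij}$: identify $\mathbb F_2^2$ and $P$ with $\mathbb F_4$, and take multiplication. Put
$$\phi=\mu+\lambda\,\partial g:M\to P,\qquad g'=g+h\phi .$$

Since $P\subset S$ and $g,h$ are linked, $g'$ is a grid. Moreover,
$$\lambda\,\partial g'=\lambda\,\partial g+\phi=\mu ,$$
so all nine entries of $g'$ are ramified. By Lemma 2, $\delta(g')=0$.

By (2), $\delta(g')=\delta(g)+h(\phi e_{11})\,h(\phi e_{22})$. The last product vanishes by (1), because both arguments lie in $P$. Hence $\delta(g)=0$. ∎

## 4. Proof of Theorem A

### The group

Let $U=M\oplus M\oplus\mathbb F_2^3$, of dimension $11$. Let $w_1,w_2,w_3$ be the standard basis of the last summand, and put
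$$u_1=(e_{11},e_{11},0),\qquad u_2=(e_{22},e_{22},0),\qquad w_4=u_2+w_1+w_2+w_3 .$$
Define
$$\Sigma=\big\{(x,y,0)\ne0:\ x,y\in S\big\}\ \cup\ \big\{w_i,\ w_i+u_1:\ 1\le i\le4\big\}.$$

This set has $99+8=107$ elements and spans $U$. Evaluation on $\Sigma$ embeds $A=\operatorname{Hom}(U,\mu_2)\cong\mu_2^{11}$ in the centre $\mu_2^\Sigma$ of $\mathrm{SL}_2^\Sigma$. Set
$$G=\mathrm{SL}_2^{\Sigma}/A .$$

Call an additive map $Q:U\to H^2(K)$ *admissible* if $Q(\sigma)$ is a symbol for every $\sigma\in\Sigma$.

The kernel $C=\mu_2^\Sigma/A$ of $G\to\mathrm{PGL}_2^\Sigma$ is central. Its character group is $R=\ker(\mathbb F_2^\Sigma\to U)$. So there is an exact sequence
$$H^1(K,G)\to H^1(K,\mathrm{PGL}_2)^\Sigma\to H^2(K,C)=\operatorname{Hom}\big(R,H^2(K)\big).$$
The last map sends a family of quaternion algebras $(D_\sigma)$ to $r\mapsto\sum r_\sigma[D_\sigma]$.

Consequently, every $G$-torsor over $K$ determines an admissible map $Q$, naturally in $K$, and every admissible map comes from a $G$-torsor.

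### The invariant

An admissible $Q$ gives two linked grids,
$$g(x)=Q(x,0,0),\qquad h(y)=Q(0,y,0).$$
Put $\xi(Q)=\delta(g)$. This defines a natural transformation $\xi:H^1(-,G)\to H^4(-)$.

**Proposition 4.** *For every admissible $Q$ over $K$, the class $\xi(Q)$ lies in $H^4_{\rm nr}(K/k)$.*

*Proof.* The classes $Q(u_1)$, $Q(w_i)$ and $Q(u_1+w_i)$ are symbols. Lemma 1 gives $Q(u_1)Q(w_i)=0$. Summing over $i=1,\dots,4$ gives $Q(u_1)Q(u_2)=0$.

By (2), this product is $\delta(g)+\delta(h)$. Hence
$$\xi(Q)=\delta(g)=\delta(h).$$

Suppose that this class ramifies at some valuation, and pass to the completion. There $\delta(h)$ is ramified, so $\delta(g)=0$ by Lemma 3. This contradicts $\delta(g)=\delta(h)$. ∎

**Proposition 5.** *There are a field $K\supset k$ and an admissible $Q$ over $K$ with $\xi(Q)\ne0$.*

*Proof.* **Step 1: two linked grids.** Let $E=k(x_1,x_2,y_1,y_2)$ be purely transcendental. Obtain $K_0$ by adjoining four further quadruples of indeterminates.

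Let $y_1',y_2'$ be the values of the norm form of $E(\sqrt{x_1},\sqrt{x_2})/E$ on the first two quadruples. Let $x_1',x_2'$ be the values of the norm form of $E(\sqrt{y_1},\sqrt{y_2})/E$ on the other two. By transitivity of norms,
$$(x_i,y_j')=(x_i',y_j)=0.\tag{3}$$

Put $x_3=x_1x_2$, and define $y_3,x_3',y_3'$ in the same way. Then (3) holds for $1\le i,j\le3$. Define grids by
$$g_{ij}=(x_i,y_j),\qquad h_{ij}=(x_i',y_j').$$
They are linked, because (3) gives $g_{ij}+h_{lm}=(x_ix_l',\,y_jy_m')$.

The class $\delta(g)=(x_1,y_1,x_2,y_2)$ is nonzero over $K_0$, as successive residues show.

The class $\delta(h)$ is also nonzero. Indeed, over an algebraic closure $\bar E$, each norm form is a product of four independent linear forms in its own quadruple. So $x_1',y_1',x_2',y_2'$ belong to a system of independent generators of the rational function field $\bar EK_0$ over $\bar E$, and the same residue argument applies.

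**Step 2: identifying the two classes.** Put
$$a=x_1x_1',\quad b=y_1y_1',\quad c=x_2x_2',\quad d=y_2y_2' .$$
Then $(a,b)=g_{11}+h_{11}$ and $(c,d)=g_{22}+h_{22}$. By (2),
$$(a,b,c,d)=\delta(g)+\delta(h).$$

Let $n$ be the norm form of the quaternion algebra $(a,b)$. Let $K$ be the function field over $K_0$ of the affine quadric
$$n(v)-c\,n(v')=d,\tag{4}$$
where $v,v'$ are quadruples of coordinates. Its projective closure is defined by a nine-dimensional subform of $\langle\!\langle a,b,c,d\rangle\!\rangle$.

By (F5), the kernel of $H^4(K_0)\to H^4(K)$ is $\{0,\delta(g)+\delta(h)\}$. By Step 1, $\delta(g)$ is not in this kernel. Hence
$$\delta(g)_K\ne0.$$
Since $(a,b)\,g_{22}=\delta(g)$, the quaternion algebra $D=(a,b)_K$ is a division algebra.

**Step 3: the remaining eight symbols.** Put $\nu=n(v)$ and $\nu'=n(v)n(v')$. Both are nonzero reduced norms of $D$. Equation (4) says
$$\frac{c\,n(v')}{n(v)}+\frac d{n(v)}=1.$$
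The Steinberg relation gives $(c\nu',d\nu)=0$, that is,
$$(c,d)=(c,\nu)+(d\nu,\nu').\tag{5}$$

Let $\eta$ be any nonzero reduced norm of $D$, and let $f\in K^\times$. Then $\eta$ is a norm from some quadratic subfield $K(\sqrt s)\subset D$. Thus $[D]=(s,r)=(s,r\eta)$ for some $r$. It follows that
$$(f,\eta)=(f,r)+(f,r\eta),$$
$$[D]+(f,r)=(sf,r),\qquad [D]+(f,r\eta)=(sf,r\eta).$$

Apply this to both terms on the right of (5). We obtain
$$(c,d)=\rho_1+\rho_2+\rho_3+\rho_4,$$
where each $\rho_i$ and each $\rho_i+[D]$ is a symbol.

Define $Q$ by $Q(x,y,0)=g(x)+h(y)$ and $Q(w_i)=\rho_i$ for $i\le3$. Then $Q(u_1)=[D]$, $Q(u_2)=(c,d)$ and $Q(w_4)=\rho_4$. So $Q$ is admissible, and $\xi(Q)=\delta(g)_K\ne0$. ∎

### Conclusion

By Proposition 5 and (F3), $\xi$ is nonzero on the generic torsor over $k(V)^G$. By Proposition 4, its value there is unramified. Now (F2) shows that $k(V)^G$ is not retract rational.

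If $G\subset\mathrm{SL}_N$, take for $V$ the space of $N\times N$ matrices, with $G$ acting by right multiplication. Then $k(V)^G$ is the function field of $\mathrm{GL}_N/G\cong\mathbb G_m\times\mathrm{SL}_N/G$. The last assertion of Theorem A follows from (F2). ∎

## 5. Proof of Theorem B

The following standard description also underlies [AOV].

**Lemma 6.** *Let $\operatorname{char}k=0$. Let a connected group $F$, with Lie algebra $\mathfrak f$, act linearly on $W$ with finite generic stabilizers. Put $Z=k(W)^F$, and let $\mathcal D$ be the ring of $Z$-linear differential operators on $k(W)$. Then*
$$D(\mathfrak f\ltimes W^*)=\operatorname{Frac}\mathcal D,$$
*and its centre is $Z$.*

*Proof.* Inverting the nonzero elements of $k[W]$ in the enveloping algebra gives the smash product $k(W)\#\,\mathcal U(\mathfrak f)$.

By Rosenlicht's theorem, $k(W)/Z$ has transcendence degree $\dim F$. Since generic stabilizers are finite, a basis of $\mathfrak f$ is a $k(W)$-basis of $\operatorname{Der}_Zk(W)$. Comparing associated graded rings identifies the smash product with $\mathcal D$.

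An operator commuting with $k(W)$ lies in $k(W)$. So the centre of $\mathcal D$ is $k(W)^{\mathfrak f}=Z$. In a nonzero two-sided ideal, a nonzero element of least order commutes with $k(W)$, and is therefore a unit. Thus $\mathcal D$ is simple.

If $z$ is central in $\operatorname{Frac}\mathcal D$, then $\{x\in\mathcal D:zx\in\mathcal D\}$ is a nonzero two-sided ideal. Hence $z\in\mathcal D$, and so $z\in Z$. ∎

Apply Lemma 6 to $(G,V)$. The centre of $D(\mathfrak g)$ is $k(V)^G$, and Theorem B follows from Theorem A. ∎

## 6. Proof of Theorem C

### A flat bundle over one orbit

Give $k^3$ its standard scalar product. Let $B\subset\mathrm{GL}_2$ be the triangular group, with diagonal entries $\lambda,\mu$ and off-diagonal entry $\nu$. The group $\mathrm{SO}_3\times B$ acts on pairs of vectors by
$$(u,w)\longmapsto(\lambda\,gu,\ \mu\,gw+\nu\,gu).$$
The functions
$$a=u\cdot u,\qquad b=w\cdot w-(u\cdot w)^2/a$$
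are multiplied by $\lambda^2$ and $\mu^2$, respectively. By Gram–Schmidt, the locus $a\ne0$, $b\ne0$ is one orbit. The map $(\lambda,\mu)$ identifies the stabilizer of an orthonormal pair with $\{\pm1\}^2$.

Take five copies, indexed by $1,\dots,5$ read cyclically. The connected $30$-dimensional group $F=(\mathrm{SO}_3\times B)^5$ has an open orbit $\mathcal O\subset k^{30}$ with stabilizer $\Gamma=\{\pm1\}^{10}$.

Let $F$ act on $k^6$ by multiplying the coordinates $z_0,z_1,\dots,z_5$ by the characters
$$\chi_0=\lambda_1\cdots\lambda_5,\qquad \chi_i=\frac{\mu_i}{\lambda_{i+1}\lambda_{i+2}}\quad(1\le i\le5).$$
Put
$$W=k^{30}\oplus k^6,\qquad \mathfrak h=\mathfrak f\ltimes W^*.$$
Then $\mathfrak h$ is algebraic, of dimension $66$.

The part of $W$ above $\mathcal O$ is the flat bundle $F\times_\Gamma k^6$. Its monodromy $\Gamma\to\{\pm1\}^6$ is surjective. Consider the invariants
$$c_0=\frac{z_0^2}{a_1\cdots a_5},\qquad c_i=\frac{z_i^2\,a_{i+1}a_{i+2}}{b_i}\quad(1\le i\le5).$$

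Each fibre of $c:\mathcal O\times\mathbb G_m^6\to\mathbb G_m^6$ is a $\{\pm1\}^6$-cover of $\mathcal O$. By surjectivity of the monodromy, it is a single $F$-orbit. Rescaling the $z_i$ identifies it with
$$X=\big\{z_0^2=a_1\cdots a_5,\quad b_i=z_i^2a_{i+1}a_{i+2}\ \ (1\le i\le 5)\big\}\subset\mathcal O\times\mathbb G_m^6 .$$

This construction works in every characteristic $\ne2$. It defines a smooth affine scheme $X$ over $\mathbb Z[1/2]$, with geometrically integral fibres of dimension $30$.

The next argument is of the type introduced by Saltman [Sa].

**Proposition 7.** *Over every algebraically closed field $k$ of characteristic $\ne2$, we have $H^2_{\rm nr}(k(X)/k)\ne0$. Hence $X_k$ is not stably rational.*

*Proof.* Let $K_1=k(a_1,\dots,a_4,z_0,\dots,z_5)$, a rational function field in ten variables. It contains $a_5$ and all the $b_i$.

The generic fibre of $X$ over $K_1$ is the product of $\mathbb A^5$ with five varieties $Y_i$. Here $Y_i$ parametrizes orthogonal pairs of vectors with squared lengths $a_i,b_i$. It is an $\mathrm{SO}_3$-torsor. It has a point over an extension field exactly when $(a_i,b_i)$ splits there, and it is then rational. So $Y_i$ is stably birational to the conic of $(a_i,b_i)$.

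Applying (F5) five times, we find that the kernel of $H^2(K_1)\to H^2(k(X))$ is spanned by
$$(a_i,b_i)=(a_i,\,a_{i+1}a_{i+2}),\qquad1\le i\le5.\tag{6}$$

Let $J\subset H^1(K_1)$ be the span of the classes of the $a_i$. It has dimension four, the only relation being that $a_1\cdots a_5$ is a square. Successive residues show that $\Lambda^2J\to H^2(K_1)$ is injective.

Setting $\omega(a_i,a_j)=1$ for all $i\ne j$ gives a well-defined nondegenerate alternating form on $J$. Regarded as a linear form on $\Lambda^2J$, it kills the classes (6) but not $(a_1,a_2)$. Hence
$$\alpha=(a_1,a_2)\ne0\quad\text{in }H^2(k(X)).$$

In $H^2(k(X))$, put $\alpha_i=(a_i,a_{i+1})$. By (6), also $\alpha_i=(a_i,a_{i+2})$. Expanding $(a_i,a_1\cdots a_5)=0$ gives $\alpha_{i+3}=\alpha_{i+4}$. So all $\alpha_i$ equal $\alpha$, and
$$(x,y)=\omega(x,y)\,\alpha\qquad(x,y\in J).$$

For any discrete valuation of $k(X)/k$, the classes of even valuation form a subspace of $J$ of dimension at least three. This subspace is not totally isotropic. Thus $\alpha$ is the symbol of two units, and is unramified. ∎

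### Parts 1 and 2

Return to characteristic $0$. The generic fibre $X_c$ of $c$ becomes isomorphic to $X$ over an algebraic closure of $k(c)$. In particular, it is geometrically integral, so $k(c)$ is algebraically closed in $k(W)$. The field $k(W)^F$ contains $k(c)$ and has transcendence degree $36-30=6$. Lemma 6 therefore gives
$$Z=k(W)^F=k(c_0,\dots,c_5).$$
This proves part 1.

Write $\mathfrak h^*=\mathfrak f^*\times W$. If $w\in W$ has finite stabilizer, the vector group $W^*$ acts transitively on $\mathfrak f^*\times\{w\}$. So the general coadjoint orbit is $\mathfrak f^*\times Fw\cong\mathbb A^{30}\times X$. Part 2 follows from Proposition 7.

In the terminology of [IZ], these orbits are primary spaces over the open coadjoint orbit $\mathfrak f^*\times\mathcal O$ of the subalgebra $\mathfrak f\ltimes(k^{30})^*$. They cover that rational orbit with degree $64$.

### Part 3

We use reduction modulo $p$, following Premet [Pr] and Tikaradze [Ti].

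**Lemma 8.** *Let $Y$ be a smooth affine scheme over $\mathbb Z[1/2]$ with geometrically integral fibres of dimension $m$. Let $\Omega$ be a field of characteristic $0$. Suppose that the skew field of differential operators on $Y_\Omega$ is $\Omega$-isomorphic to a Weyl skew field over $\Omega$. Then $Y_\kappa$ is stably rational for some field $\kappa$ of odd characteristic.*

*Proof.* For a $\mathbb Z[1/2]$-algebra $R$, let $\mathcal A_R$ be the algebra of crystalline differential operators on $Y_R$. This is the enveloping algebra of the tangent Lie algebroid. Its formation commutes with base change, and its associated graded ring is the coordinate ring of $T^*Y_R$. Over a field it is a Noetherian domain. In characteristic $0$ it is the usual ring of differential operators.

Fix algebra generators $\gamma_1,\dots,\gamma_l$ of $\mathcal A_{\mathbb Z[1/2]}$. By hypothesis there are elements $t_1,\dots,t_{2n}$ of $\operatorname{Frac}\mathcal A_\Omega$ satisfying the Weyl relations, and noncommutative polynomials $P_j,P_j'$ over $\Omega$, such that
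$$P_j(t)\,\gamma_j=P_j'(t),\qquad P_j(t)\ne0.\tag{7}$$
These finitely many data are defined over the fraction field $K$ of a finitely generated subring $R\subset\Omega$. After localizing, we may assume that $R$ is smooth over $\mathbb Z[1/2]$.

For a large prime $p$, localize $R$ at a prime minimal over $p$. This gives a discrete valuation ring with uniformizer $p$. Let $\kappa$ be its residue field.

Since $\mathcal A_\kappa$ is a domain, the $p$-adic order defines a valuation on $\operatorname{Frac}\mathcal A_K$, with residue skew field
$$\Delta=\operatorname{Frac}\mathcal A_\kappa .$$
A fixed nonzero element of $\mathcal A_R$ has value zero for all large $p$, because its principal symbol vanishes on only finitely many prime divisors of $T^*Y_R$. The same then holds for a fixed nonzero element of $\operatorname{Frac}\mathcal A_K$.

Choose $p$ so that the $t_i$, the $P_j(t)$ and all nonzero coefficients of the $P_j,P_j'$ have value zero. The residues $\bar t_i$ satisfy the Weyl relations. By (7), they generate $\Delta$ as a skew field over $\kappa$.

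The field $C=\kappa(\bar t_1^{\,p},\dots,\bar t_{2n}^{\,p})$ is central in $\Delta$. The $n$-th Weyl algebra in characteristic $p$ is Azumaya of degree $p^n$ over the polynomial ring in the $p$-th powers of its generators. So the $C$-algebra generated by the $\bar t_i$ is central simple of degree $p^n$. It is a finite-dimensional domain, hence a skew field, hence all of $\Delta$.

On the other hand, $\mathcal A_\kappa$ is Azumaya of degree $p^m$ over its centre, the coordinate ring of the Frobenius twist of $T^*Y_\kappa$ [BMR, §§1.3 and 2.2]. This twist is isomorphic to $T^*Y_\kappa$, because $Y_\kappa$ is defined over $\mathbb F_p$.

Comparing degrees and centres gives $n=m$ and $C\cong\kappa(T^*Y)$. This field has transcendence degree $2m$ and is generated by $2m$ elements. It is therefore purely transcendental, and $Y_\kappa$ is stably rational. ∎

Now let $Z'/Z$ be any field extension. By Lemma 6, $D(\mathfrak h)\otimes_ZZ'$ is a localization of the ring of differential operators on the geometrically integral variety $(X_c)_{Z'}$. Its skew field of fractions has centre $Z'$, by the argument of that lemma.

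If this were a Weyl skew field, it would be one over its centre $Z'$. Extend scalars to an algebraic closure $\Omega$ of $Z'$, over which $X_c$ becomes $X$. Lemma 8 would then make $X$ stably rational over a field of odd characteristic, and hence over its algebraic closure. This contradicts Proposition 7 and completes the proof of Theorem C. ∎
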